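\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Fl}{\underline{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Pa}{\mathcal{P}}
\DeclareMathOperator{\Log}{Log}

\title{Smooth Convex Function Constrained Optimization Is\\ Slightly Harder Than Unconstrained Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the deterministic first-order oracle complexity of smooth convex function-constrained optimization up to absolute constants. Let $K=LR^2/\ep$, where $L$ is the smoothness constant of the objective and constraints, $R$ bounds the distance to a solution, and $\ep$ is the accuracy. Let $\mu$ bound the norm of a Lagrange multiplier. Unconstrained problems require $\Theta(\sqrt K)$ queries. With constraints, the ACGD method of Zhang and Lan guarantees $O(\sqrt{K(1+\mu)})$, and level-set methods guarantee $O(\sqrt K\log(1/\ep))$. We show that the true complexity is
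\[
\Theta\Big(\sqrt{K\,\min\{\log K,\ \log\log\log\mu\}}\Big)
\]
over the whole parameter range, with logarithms truncated below at $1$. The upper bound is attained by a multiscale level search method that needs no constraint qualification and knows neither $L$, $\mu$ nor $\ep$. The lower bound holds for all deterministic methods, already with a linear objective and one strictly feasible constraint. As a consequence, the complexity of smooth convex simple bilevel optimization is $\Theta(\sqrt{K\log K})$.
\end{abstract}

\section{Introduction}\label{sec:intro}
We study the problem
\begin{equation}\label{eq:prob}
F_*:=\min_{x\in X}\ \{F(x):=f(x)+u(x)\}\quad\text{s.t.}\quad g(x)\le 0 .
\end{equation}
The closed convex set $X\subseteq\R^d$ and the convex function $u$ are known. The smooth convex functions $f$ and $g=(g_1,\dots,g_m)$ are accessed through an oracle that returns their values and gradients. Following Zhang and Lan \cite{ZL}, we fix a weight $c>0$ and call $x\in X$ an \emph{$\ep$-solution} if
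\[
F(x)-F_*\le\ep\quad\text{and}\quad \norm{[g(x)]_+}\le \ep/c .
\]
Three parameters describe the problem. The function $f+\lambda^\top g$ is $L$-smooth for every $\lambda\ge0$ with $\norm\lambda\le c$. Some solution lies within distance $R$ of the starting point. Some Lagrange multiplier $\lambda^*$ satisfies $\norm{\lambda^*}\le c\mu$, where $\mu=\infty$ means that no multiplier is assumed to exist. We put $K:=LR^2/\ep$. Without function constraints the oracle complexity is $\Theta(\sqrt K)$ \cite{NY,Nes83}.

Existing methods for \eqref{eq:prob} approach this benchmark in two ways (see Table~\ref{tb:lit}). The first works with the Lagrangian. The ACGD method \cite{ZL} finds an $\ep$-solution in $O(R\sqrt{L(\Lambda_c)/\ep})$ queries, where $L(\Lambda_c)$ is the largest smoothness constant of $f+(\lambda^*+\lambda)^\top g$ over $\lambda\ge0$, $\norm\lambda\le c$. This constant lies between $L$ and $(1+\mu)L$, and it has the latter order already for an affine $f$ and one constraint. The later methods in \cite{ZG,LZ} cover more general problems and also depend polynomially on the multiplier. The lower bound in \cite{ZL} shows that the ACGD rate is optimal as a function of $L(\Lambda_c)$ alone. Its hard instance has $L(\Lambda_c)=O(L)$, however, so it does not show that a large multiplier makes the problem harder.

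The second approach searches for $F_*$ as the root of a value function \cite{LNN,Nes18,LNS,ABDFR}. Deng, Lan and Lin \cite{DLL} show that $O(\sqrt K)$ queries suffice if $F_*$ is known. When it is not, their secant method and the bisection method of Zhang, Chen, Xu and Zhang \cite{ZCXZ} pay a factor of up to $\log(1/\ep)$. To our knowledge these are the best bounds for large multipliers, and no lower bound above $\sqrt K$ was known. This leaves the following question.

\begin{center}
\fbox{\parbox{0.8\textwidth}{Do $O(\sqrt K)$ queries suffice whatever the size of the multiplier? If not, how many are needed?}}
\end{center}

\begin{table}[t]
\centering
\caption{Oracle complexity of \eqref{eq:prob}, up to constants. The factor $\log(1/\ep)$ also hides the range of the objective. In \cite{DLL}, violations are measured in $\ell_\infty$ and multipliers in $\ell_1$.}\label{tb:lit}
\smallskip
\begin{tabular}{|l|l|l|}
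\hline
Method & Queries & Requires\\ \hline
ACGD \cite{ZL} & $\sqrt{K(1+\mu)}$ & $L(\Lambda_c)$, or bounded $X$\\
Polyak minorant \cite{DLL} & $\sqrt K$ & the value $F_*$\\
Secant \cite{DLL} & $\sqrt K\min\{(1+\mu)\log(2+\mu),\log(1/\ep)\}$ & bounded $X$\\
Bisection \cite{ZCXZ} & $\sqrt K\log(1/\ep)$ & $L$, bounded $X$\\ \hline
MLS (Theorem \ref{thm:upper}) & $\sqrt{K\min\{\log K,\log\log\log\mu\}}$ & $R$\\
Lower bound (Theorem \ref{thm:lower}) & $\sqrt{K\min\{\log K,\log\log\log\mu\}}$ & \\ \hline
\end{tabular}
\end{table}

The answer to the first part is no, and the following theorem settles the second. Write $\Log s:=\log_2(2+s)$ and
\[
h(K,\mu):=\min\{\Log K,\ \Log\Log\Log\mu\}.
\]

\begin{theorem}\label{thm:main}
For all $K\ge1$ and $\mu\in[0,\infty]$, the least number of queries with which a deterministic method finds an $\ep$-solution of every problem \eqref{eq:prob} with parameters $(L,R,\mu)$, in every dimension, is $\Theta\big(\sqrt{K\,h(K,\mu)}\big)$. The implied constants are absolute.
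\end{theorem}

Thus the factor $\sqrt{1+\mu}$ in the ACGD guarantee can be replaced by $\sqrt{\Log\Log\Log\mu}$, and by nothing of smaller order that holds for all $K$. With no assumption on multipliers the complexity is $\Theta(\sqrt{K\Log K})$.

The upper bound comes from the Multiscale Level Search (MLS) method. Its elementary step is a variant of Lan's accelerated prox-level step \cite{Lan15}, in which the level is chosen after the new cut has been seen. Bisection on a logarithmic scale is used for an unknown stepsize by Carmon and Hinder \cite{CH}. Rechecking earlier decisions and backtracking is familiar from noisy binary search \cite{FRPU} and interactive coding \cite{Sch}. What is new is the combination of such rechecking with two stepsizes, which makes $H$ scales cost a factor $\sqrt H$ rather than $H$. The lower bound starts from the resisting oracle of Nemirovsky and Yudin \cite{NY}, smoothed as by Guzm\'an and Nemirovski \cite{GN}. We add a mechanism that lets the oracle withdraw cuts it has already shown.

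Section~\ref{sec:mls} develops the MLS method and Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:bilevel} treats simple bilevel problems, and Section~\ref{sec:concl} concludes.

\subsection{Notations \& Assumptions}
\begin{itemize}
\item Norms are Euclidean. The function $u$ is continuous on $X$, and $f,g_i$ are convex and differentiable on $\R^d$. A function is $L$-smooth if its gradient is $L$-Lipschitz. If $f$ is $L_f$-smooth and $g_i$ is $L_{g_i}$-smooth, one may take $L=L_f+c\norm{(L_{g_1},\dots,L_{g_m})}$.
\item The starting point is $x^0\in X$, and $X_R:=\{x\in X:\norm{x-x^0}\le R\}$ contains a solution $x^*$.
\item A Lagrange multiplier is a vector $\lambda^*\ge0$ such that $F_*\le F(x)+(\lambda^*)^\top g(x)$ for all $x\in X$.
\item $\ell_f(\cdot;y)$ and $\ell_g(\cdot;y)$ are the linearizations of $f$ and $g$ at $y$.
\item Only oracle queries are counted. Computations with $X$, $u$ and past answers are free.
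\end{itemize}

\section{The Multiscale Level Search Method}\label{sec:mls}
Subsection~\ref{sub:method} describes the method, Subsection~\ref{sub:results} states its guarantees, and Subsection~\ref{sub:proofs} proves them. We make no attempt to optimize constants.

\subsection{The MLS method}\label{sub:method}
For a \emph{level} $t\in\R$, let
\[
\psi_t(x):=\max\{F(x)-t,\ c\norm{[g(x)]_+}\}.
\]
This function is jointly convex in $(t,x)$ and nonincreasing in $t$. The method stores the set $\Y\subseteq X_R$ of queried points, and forms
\[
\hat X:=\{x\in X_R:\ \ell_g(x;y)\le0\ \ \forall y\in\Y\},\qquad
\hat F(x):=\max_{y\in\Y}\ell_f(x;y)+u(x),\qquad \Fl:=\min_{\hat X}\hat F .
\]
Since $x^*\in\hat X$ and $\hat F\le F$, we have $\Fl\le F_*$. Progress at level $t$ is measured by
\[
V(t):=\min_{y\in\Y}\psi_t(y),\qquad
\rho(t):=\begin{cases}\min\{\norm{x-x^0}^2:\ x\in\hat X,\ \hat F(x)\le t\}&\text{if }t>\Fl,\\ \infty&\text{if }t\le\Fl.\end{cases}
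\]
Both are nonincreasing in $t$, and $\rho(t)\le R^2$ whenever it is finite. A new query can only decrease $V$ and increase $\rho$ and $\Fl$. We call $V(\Fl)$ the \emph{gap}. Once the gap is at most $\ep$, the point of $\Y$ attaining it is an $\ep$-solution.

The method runs in stages. A stage receives $t_0\le\Fl$, a number $U>0$ with $V(t_0)\le U$, and an integer $N\ge4$. Its goal is to bring the gap down to $3U/4$. We call $N$ \emph{valid} if $N^2U\ge LR^2$. A level $t$ is \emph{solved} if $V(t)\le U/2$ and \emph{certified} if $t\le\Fl$. A level with both properties achieves the goal.

\begin{algorithm}[htb]
\caption{$\textsc{Step}(l,r,\theta)$, for $t_0\le l\le r$ with $l$ unsolved, $r$ uncertified, and $\theta\in(0,1]$}
\begin{algorithmic}[1]
\State Let $\bar x$ attain $V(l)$ and let $p$ attain $\rho(r)$. Set $\rho^+\gets\rho(r)+R^2/(2N^2\theta)$.
\State Query $y=(1-\theta)\bar x+\theta p$.
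\State Set $\tau\gets\min\{\hat F(x):x\in\hat X,\ \norm{x-x^0}^2\le\rho^+\}$, with $\min\emptyset=\infty$.\label{ln:tau}
\State If $\tau\le r$, take a minimizer $q$ in Line \ref{ln:tau} and query $x^+=(1-\theta)\bar x+\theta q$.
\State \Return $\tau$.
\end{algorithmic}
\end{algorithm}

Lemma~\ref{lm:step} will show that \textsc{Step} increases $\rho$ below $\tau$ and decreases $V$ above $\tau$. The routine $\textsc{Test}(t)$ repeats $\textsc{Step}(t,t,1/N)$ until $t$ is solved or certified. It costs $O(N)$ queries, so we can afford only a few tests. Most decisions will instead be tentative, and will be rechecked later.

\paragraph{Scores.} Each stage selects an integer $H$ with $2\le H\le N^2$. Put $M:=2N\sqrt H$ and
\[
a(t):=\begin{cases}2M(1-V(t)/U)&\text{if $t$ is unsolved},\\ \infty&\text{if $t$ is solved},\end{cases}
\qquad b(t):=M\rho(t)/R^2\qquad(t\ge t_0).
\]
Then $a$ is nondecreasing in $t$, $b$ is nonincreasing in $t$, and queries can only increase both. Their finite values lie in $[0,M]$. We use the stepsizes $\theta_1:=1/(N\sqrt H)$ and $\theta_2:=\sqrt H/N$. The routine $\textsc{Probe}(t)$ calls $\textsc{Step}(t,t,\theta_1)$ and then $\textsc{Step}(t,t,\theta_2)$. It skips a call if $t$ is solved or certified at that moment.

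\paragraph{Intervals.} An interval of levels $I=[l,r]$ has the \emph{potential}
\[
P(I):=a(l)+b(r)+\pi(I).
\]
The term $\pi$, a number $s_0$, and a routine $\textsc{Split}(I)$ for intervals of finite potential depend on which of two modes is used.
\begin{itemize}
\item \emph{Grid mode}, used when $2^H\le N$. Let $k:=2^H$ and $s_0:=M/k$. Endpoints are restricted to $t_0$ and the points $t_i:=t_0+2^{i-3}U$, $1\le i\le 2^k$. If $I$ consists of $w\ge2$ grid cells, then $\pi(I):=s_0(k-\lceil\log_2w\rceil)$. A single cell has $\pi(I):=\infty$. \textsc{Split} cuts $I$ into parts of $\lceil w/2\rceil$ and $\lfloor w/2\rfloor$ cells, without any query.
\item \emph{Continuous mode}, used when $2^H>N$ and $H\ge4$. Let $s_0:=1$ and $\pi\equiv0$. \textsc{Split} calls $\textsc{Step}(l,r,\theta_1)$. It cuts $I$ at $\tau$ if $l<\tau<r$, and returns $I$ uncut otherwise.
\end{itemize}
In both modes, $P$ does not decrease with time or on passing to a subinterval, and its finite values lie in $[0,3M]$. Put $s_j:=4^js_0$. One has
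\begin{equation}\label{eq:scales}
1\le s_0\le M\quad\text{and}\quad s_H>3M .
\end{equation}
Indeed, in grid mode $s_H=2^HM$, and in continuous mode $s_H=4^H>2^HN\ge6N\sqrt H$.

Algorithm~\ref{alg:refine} raises the potential on all of $I$ by about $s_j$. It repeatedly works at the next smaller scale, and then chooses the part in which to continue. A \emph{partition} is a list of consecutive closed intervals, and a \emph{breakpoint} is a common endpoint of two of them.

\begin{algorithm}[htb]
\caption{The multiscale search}\label{alg:refine}
\begin{algorithmic}[1]
\Function{Select}{$\Pa,\alpha,\beta$}\Comment{$\Pa$ is a partition with at most three intervals}
\While{$\Pa$ has more than one interval}
\If{a breakpoint $t$ has $b(t)\ge\beta$} delete the intervals to the left of $t$.
\ElsIf{a breakpoint $t$ has $a(t)\ge\alpha$} delete the intervals to the right of $t$.
\Else\ perform a \emph{round}: call \textsc{Probe} once at each breakpoint.
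\EndIf
\EndWhile
\State \Return the remaining interval.
\EndFunction
\Function{Refine}{$j,I$}\Comment{$I=[l,r]$ has finite potential}
\State If $j=0$, \Return $\textsc{Split}(I)$.
\State Set $P_0\gets P(I)$, $\alpha\gets a(l)+2s_j$, $\beta\gets b(r)+2s_j$ and $J\gets I$.
\While{$P(J)<P_0+s_j$}
\State $J\gets\textsc{Select}(\textsc{Refine}(j-1,J),\alpha,\beta)$.
\EndWhile
\State \Return the partition of $I$ obtained by cutting at the endpoints of $J$.
\EndFunction
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[htb]
\caption{$\textsc{Stage}(t_0,U,N)$}\label{alg:stage}
\begin{algorithmic}[1]
\State Set $H\gets2$.
\While{$2^H\le N$}
\State Set $\bar t\gets t_0+2^{2^{k}-3}U$ with $k=2^H$, and call $\textsc{Test}(\bar t)$.
\State If $\bar t$ is solved, go to Line \ref{ln:search} in grid mode. Otherwise set $H\gets2H$.
\EndWhile
\State Set $\bar t\gets\max_{x\in X_R}\{\ell_f(x;x^0)+u(x)\}+N^2U$ and call $\textsc{Test}(\bar t)$.\label{ln:top}
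\State If $\bar t$ is certified, give up. Otherwise proceed in continuous mode.
\State Let $I=[t_0,\bar t]$, and let $j$ be the least index with $s_j>3M$.\label{ln:search}
\State Set $\Pa\gets\textsc{Refine}(j,I)$ if $P(I)<\infty$, and $\Pa\gets\{I\}$ otherwise.
\State Set $[l,r]\gets\textsc{Select}(\Pa,\infty,\infty)$.\label{ln:last}
\State Query the midpoint of two points that attain $V(t_0)$ and $V(r)$.
\end{algorithmic}
\end{algorithm}

\paragraph{The outer loop.} The MLS method queries $x^0$, records the resulting value of $\Fl$ as $F_1$, and queries a minimizer of $\hat F$ over $\hat X$. While the gap is positive, it repeats the following. It sets $t_0=\Fl$ and $U=V(\Fl)$, and runs $\textsc{Stage}(t_0,U,N)$ for $N=4,8,16,\dots$ until the gap is at most $3U/4$. A run is cut off if its number of queries is about to exceed $2\cdot10^4N\sqrt H$, for the current value of $H$.

\subsection{Convergence results}\label{sub:results}
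The cost of a stage is as follows.

\begin{proposition}\label{pr:stage}
If $N$ is valid, then $\textsc{Stage}(t_0,U,N)$ neither gives up nor is cut off, and it ends with $V(\Fl)\le3U/4$.
\end{proposition}

Summing over the stages gives the upper bound in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:upper}
Let $\ep>0$ satisfy $K\ge1$, and put $\mu':=\min\{\mu,(F_*-F_1)/\ep\}$. Given only $x^0$, $R$ and $c$, the MLS method reaches a gap of at most $\ep$, and hence an $\ep$-solution, within $O\big(\sqrt{K\,h(K,\mu')}\big)$ queries.
\end{theorem}

We make three comments. First, the gap is computable, so the method can stop with a certificate. Second, for any fixed problem the bound is $O(\ep^{-1/2}\sqrt{\log\log\log(1/\ep)})$ as $\ep\to0$, even if no multiplier exists. The factor $\log(1/\ep)$ of level-set methods is therefore reduced to the square root of a triple logarithm. Third, the comparison with \cite{ZL} concerns the worst case. On a problem with $L(\Lambda_c)=O(L)$ the ACGD bound is $O(\sqrt K)$, and running the two methods side by side gives the better of the two bounds.

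\subsection{Convergence analysis}\label{sub:proofs}
Let $\psi_t(x;y)$ denote $\psi_t(x)$ with $f$ and $g$ replaced by their linearizations at $y$. We have $c\norm{[v]_+}=\max\{\lambda^\top v:\lambda\ge0,\norm\lambda\le c\}$. For each such $\lambda$, both $f$ and $\lambda^\top g$ are $L$-smooth, because they are convex and their sum is $L$-smooth. Hence
\begin{equation}\label{eq:model}
\psi_t(x;y)\le\psi_t(x)\le\psi_t(x;y)+\tfrac L2\norm{x-y}^2 .
\end{equation}

\begin{lemma}\label{lm:step}
Let $N$ be valid and let $\textsc{Step}(l,r,\theta)$ return $\tau$. Denote values after the call by a prime. For every $t\in[l,r]$:
\begin{itemize}
\item[a)] if $t\le\tau$, then $\rho'(t)\ge\rho(r)+R^2/(2N^2\theta)$;
\item[b)] if $t\ge\tau$, then $V'(t)\le V(l)-\theta U/4$.
\end{itemize}
\end{lemma}
\begin{proof}
a) It suffices to argue with the model in Line~\ref{ln:tau}. If $\rho(t)<\rho^+$ there, then $t>\Fl$. Moving the point that attains $\rho(t)$ slightly towards a minimizer of $\hat F$ gives $x\in\hat X$ with $\norm{x-x^0}^2\le\rho^+$ and $\hat F(x)<t\le\tau$. This contradicts the definition of $\tau$.

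b) The point $p$ is the projection of $x^0$ onto the set $\{x\in\hat X:\hat F(x)\le r\}$ formed before the call. This set contains $q$, because $\tau\le r$. Therefore
\[
\norm{q-p}^2\le\norm{q-x^0}^2-\norm{p-x^0}^2\le R^2/(2N^2\theta).
\]
Also $\psi_t(q;y)=0$, $x^+-y=\theta(q-p)$ and $V(l)>U/2$. By \eqref{eq:model} and convexity,
\[
\psi_t(x^+)\le(1-\theta)\psi_l(\bar x)+\frac{L\theta^2}2\norm{q-p}^2\le(1-\theta)V(l)+\frac{\theta U}4\le V(l)-\frac{\theta U}4 .\qedhere
\]
\end{proof}

Assume from now on that $N$ is valid. In terms of scores, Lemma~\ref{lm:step} gives $b'(t)\ge b(r)+H$ or $a'(t)\ge a(l)+1$ for the stepsize $\theta_1$. For $\theta_2$ it gives $b'(t)\ge b(r)+1$ or $a'(t)\ge a(l)+H$. We draw three consequences.
\begin{itemize}
\item[(T)] \textsc{Test} makes at most $4N+1$ steps, since each lowers $V(t)$ by $U/(4N)$ or raises $\rho(t)$ by $R^2/(2N)$.
\item[(P)] \textsc{Probe} makes at most four queries. Afterwards, either one of $a(t),b(t)$ has risen by at least $H$ or is infinite, or both have risen by at least $1$.
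\item[(S)] \textsc{Split} makes at most two queries, and each returned interval has potential at least $s_0$ above the initial potential of $I$. In grid mode this holds because $\pi$ rises by $s_0$. In continuous mode, apply Lemma~\ref{lm:step} at the point of $[l,r]$ nearest to $\tau$.
\end{itemize}
The next lemma is the core of the analysis.

\begin{lemma}\label{lm:refine}
Let $0\le j\le H$ and let $I$ have finite potential $P_0$. Then $\textsc{Refine}(j,I)$ terminates, and there is $\sigma\in[s_j,2s_j]$ such that the call makes at most $350\,\sigma$ queries and each returned interval has potential at least $P_0+\sigma$.
\end{lemma}
\begin{proof}
We prove the claim by induction with $C_j$ in place of $350$, where
\[
C_0:=48,\qquad C_j:=C_{j-1}+\frac{256}H+\frac{128}{s_j}.
\]
Since $s_j\ge4^j$, we have $C_j\le 48+256+43<350$ for $j\le H$. The case $j=0$ is (S), so let $j\ge1$.

Consider one call of \textsc{Select} made directly by $\textsc{Refine}(j,I)$. A round makes at most eight queries. At its start, each breakpoint $t$ satisfies
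\begin{equation}\label{eq:window}
\alpha-2s_j\le a(t)<\alpha,\qquad \beta-2s_j\le b(t)<\beta .
\end{equation}
Call a round \emph{balanced} if both scores of every breakpoint rise by at least $1$, and \emph{fast} otherwise. By (P), a fast round raises one of at most four scores by at least $H$. By \eqref{eq:window}, the call has at most $4(2s_j/H+1)$ fast rounds and at most $\lceil 2s_j\rceil\le3s_j$ balanced rounds. A balanced round raises the potential of every remaining interval by at least $1$, because each has a breakpoint as an endpoint.

Let $S$ be the running sum of the numbers $\sigma$ supplied by the recursive calls. Let $B$ be the running number of balanced rounds. After each pass through the loop, $P(J)\ge P_0+S+B$. Hence $S+B<s_j$ at the start of each pass. A pass adds between $s_j/4$ and $s_j/2$ to $S$. So there are at most four passes, and at the end
\begin{equation}\label{eq:SB}
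S\le\tfrac32s_j,\qquad S+B\le\tfrac92s_j .
\end{equation}

Put $\sigma:=\max\{s_j,\min\{S+B,2s_j\}\}$. The final interval $J=[l',r']$ has $P(J)\ge P_0+\sigma$. If $l'>l$, then $l'$ became the left endpoint through a deletion, so $b(l')\ge\beta$ and $P([l,l'])\ge P_0+2s_j$. Symmetrically, if $r'<r$, then $a(r')\ge\alpha$ and $P([r',r])\ge P_0+2s_j$. This proves the claim on potentials.

The number of queries is at most $C_{j-1}S+8B+128(2s_j/H+1)$. The last term is at most $(C_j-C_{j-1})\sigma$. It remains to show that $C_{j-1}S+8B\le C_{j-1}\sigma$. This is clear if $S+B\le2s_j$. Otherwise $\sigma=2s_j$, and \eqref{eq:SB} and $C_{j-1}\ge48$ give
\[
C_{j-1}S+8B=(C_{j-1}-8)S+8(S+B)\le\tfrac32C_{j-1}s_j+24s_j\le 2C_{j-1}s_j .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:stage}]
The level in Line~\ref{ln:top} exceeds $F_*$, since $f$ is $L$-smooth and $N^2U>LR^2/2$. It cannot be certified, so the stage does not give up. If continuous mode is reached, then $4\le H\le2\log_2N\le N^2$, as required. In either mode, Line~\ref{ln:search} starts with $t_0$ certified and $\bar t$ solved.

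By \eqref{eq:scales}, the index in Line~\ref{ln:search} satisfies $j\le H$ and $s_j\le12M$. By Lemma~\ref{lm:refine}, \textsc{Refine} makes at most $8400M$ queries. Every interval of $\Pa$ then has potential above $3M$, hence infinite potential. In Line~\ref{ln:last}, each round raises $a+b$ by at least $2$ at each breakpoint, so there are at most $M+1$ rounds. By (T), the tests up to the current $H$ use at most $(1+\log_2H)(8N+2)$ queries. The count therefore always stays below $2\cdot10^4N\sqrt H$.

The final interval $[l,r]$ has $l$ certified, $r$ solved, and infinite potential. If $a(l)=\infty$ or $b(r)=\infty$, one level is both solved and certified, so $V(\Fl)\le U/2$. Otherwise $[l,r]=[t_i,t_{i+1}]$ is a grid cell. If $i=0$, then $V(t_0)\le V(t_1)+U/4\le3U/4$. If $i\ge1$, then $t_i=(t_0+t_{i+1})/2$. By joint convexity, the last query point $x$ satisfies $\psi_{t_i}(x)\le(U+U/2)/2$. Since $t_i\le\Fl$, the gap is at most $3U/4$ in all cases.
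\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By \eqref{eq:model}, the gap after the first two queries is at most $LR^2/2$. Consider a pass through the outer loop with $\ep<U\le LR^2/2$. By Proposition~\ref{pr:stage}, all values of $N$ tried satisfy $N\le3R\sqrt{L/U}\le3\sqrt K$.

We bound $H$ in each run, whether or not $N$ is valid. If a multiplier exists and $\bar x$ attains $V(t_0)$, then
\[
F_*\le F(\bar x)+(\lambda^*)^\top g(\bar x)\le t_0+(1+\mu)U .
\]
Also $F_*-t_0\le F_*-F_1$ and $U>\ep$. Hence $F_*-t_0\le(1+\mu')U$ in all cases. Suppose $H>2$ and put $k=2^{H/2}$. Then $k\le N$, and the level $t_0+2^{2^k-3}U$ has been certified, so that $2^{2^k}\le8(1+\mu')$. It follows that $H=O(h(K,\mu'))$.

Since $N$ doubles between runs, the pass costs $O\big(R\sqrt{L\,h(K,\mu')/U}\big)$ queries. The values of $U$ decrease by a factor of at least $4/3$ from pass to pass. Summing this geometric series over $U>\ep$ completes the proof.
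\end{proof}

\section{Lower Oracle Complexity Bound}\label{sec:lower}
In this section a method is any deterministic rule that maps past oracle answers to the next query in $\R^d$, and finally to an output. No linear-span condition is imposed.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c_0>0$ with the following property. Let $L,R,c,\ep>0$ satisfy $K\ge1$, and let $\mu\in[0,\infty]$. Every deterministic method making fewer than $c_0\sqrt{K\,h(K,\mu)}$ queries fails to return an $\ep$-solution on some problem \eqref{eq:prob} with these parameters. If $h(K,\mu)\ge80$, this problem can be taken to have $u=0$, a known linear $f$, and a single strictly feasible constraint.
\end{theorem}

The theorem follows by rescaling from the next proposition.

\begin{proposition}\label{pr:hard}
Let $H\ge2$ be an integer, let $n\ge2^{13H}$ be a multiple of $2^H$, and put $R_0^2:=2\cdot10^4\,n^3/H$. There are a compact convex set $X$ with $0\in X\subseteq\{\norm x\le R_0\}$ and a linear function $f$ with the following property. For every deterministic method making at most $n-1$ queries, there is a $1$-smooth convex $g:\R^d\to\R$ such that
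\begin{itemize}
\item[a)] the problem $f_*=\min\{f(x):x\in X,\ g(x)\le0\}$ is strictly feasible and has a multiplier $\lambda^*\le2^{2^{2^{3H}}}$;
\item[b)] the output $x$ of the method satisfies $x\notin X$, or $g(x)>n$, or $f(x)>f_*+n$.
\end{itemize}
\end{proposition}

The classical resisting oracle answers each query with an affine piece in a new direction. It spends two budgets. The offsets of the pieces must decrease, so that later pieces stay hidden. The feasible point must also move along each new direction, which uses up the radius. A steeper piece costs more offset and less radius, and the balance gives $\sqrt K$.

We add \emph{switch} variables $z_\nu\ge0$ whose prices in the objective grow geometrically. A piece with negative slope in $z_\nu$ is neutralized by turning on $z_\nu$, and then it costs no radius. The oracle decides only later whether an optimal solution can afford $z_\nu$. Keeping $H-1$ such decisions pending, on different time scales, saves a factor $H$ in the squared radius.

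\subsection{The resisting oracle}
Put
\[
k:=4^H,\qquad \gamma:=32^{-H},\qquad Q:=32^{H+1},\qquad \sigma_j:=2^{j-H}n\quad(1\le j\le H).
\]
The $\sigma_j$ are integers with $\sigma_j\ge j$. Write $x=(z,w)\in\R^{2^k}\times\R^{2n}$, and let
\[
X:=\{x: z\ge0,\ \norm x\le R_0\},\qquad f(x):=\gamma\sum_{\nu=1}^{2^k}Q^\nu z_\nu .
\]
We may assume that the method makes exactly $n-1$ queries. We treat its output as an $n$-th query.

\paragraph{State.} The oracle keeps an offset $e$, counters $v_2,\dots,v_H$, and disjoint \emph{groups} of indices $G_2,\dots,G_{H+1}$. Each index $\nu$ in a group has a slope $\Gamma_\nu>0$. For $2\le j\le H$, the group $G_j$ contains a distinguished \emph{key} $\nu_j$. Put $\delta_1:=0$ and $\delta_j:=2j\sigma_j+jv_j$ for $j\ge2$. The state defines affine functions and their envelope:
\begin{equation}\label{eq:forms}
A_j(z):=e-\delta_j-\sum_{i>j}\sum_{\nu\in G_i}\Gamma_\nu z_\nu\quad(1\le j\le H),\qquad E(z):=\max_jA_j(z).
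\end{equation}
Some indices will be declared \emph{released}. Let $\nu^*$ be the largest index released so far, or $0$ if there is none.

The operation $\textsc{Reset}(j)$ runs through $i=j,j-1,\dots,2$ in this order. For each $i$ it creates a new key $\nu_i$ and sets $G_i=\{\nu_i\}$, $\Gamma_{\nu_i}=\gamma$ and $v_i=0$. The $r$-th index ever created is $\nu^*+2^{k-r}$. Initially $e=40n$ and $G_{H+1}=\emptyset$, and $\textsc{Reset}(H)$ is performed.

\paragraph{Answering the $s$-th query $y_s=(z,w)$.} Let $\zeta:=[z]_+$.
\begin{enumerate}
\item The \emph{class} of the query is the largest $j$ with $A_j(\zeta)\ge E(\zeta)-j$. Let $A$ be one of the functions $A_i$ that attain $E(\zeta)$; its index is at most $j$. Choose a unit vector $\xi_s\in\R^{2n}$ orthogonal to $\xi_1,\dots,\xi_{s-1}$ and to the $w$-parts of $y_1,\dots,y_s$. Create the \emph{piece}
\[
p_s(z',w'):=A(z')+\sqrt{j/2}\,\langle\xi_s,w'\rangle ,
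\]
which never changes afterwards. It has \emph{mass} $1/j$, it is \emph{attached} to the current keys $\nu_{j+1},\dots,\nu_H$, and it is \emph{alive} until one of these is released. Answer with the value and gradient at $y_s$ of
\begin{equation}\label{eq:gs}
g_s(y):=\min_{x'=(z',w'),\ z'\ge0}\Big\{\max_{r\le s}p_r(x')+\tfrac12\norm{x'-y}^2\Big\}.
\end{equation}
\item If $j=1$, decrease $e$ by $1$. If $j\ge2$, increase $v_j$ by $1$ and multiply $\Gamma_\nu$ by $1+2/\sigma_j$ for all $\nu\in G_2\cup\dots\cup G_j$.
\item Let $D_i$ be the mass of the alive pieces attached to the current key $\nu_i$, with $D_1:=0$.
\begin{itemize}
\item If $D_i\ge\sigma_i$ for some $i$, take the least such $i$ and perform a \emph{release}. That is, decrease $e$ by $\delta_i$, declare $\nu_i$ released, discard the contents of $G_2,\dots,G_i$, and call $\textsc{Reset}(i)$.
\item Otherwise, if $j\ge2$ and $v_j=\sigma_j$, perform a \emph{merge}. That is, move the contents of $G_2,\dots,G_j$ into $G_{j+1}$, and call $\textsc{Reset}(j)$.
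\end{itemize}
\end{enumerate}
The hard constraint is $g:=g_n$. Each $g_s$ is the Moreau envelope of a closed convex function. It is therefore convex and $1$-smooth, and $\nabla g_s(y)=y-x'$ for the minimizer $x'$ in \eqref{eq:gs}.

\subsection{Analysis of the resisting oracle}
We first record some invariants.

\begin{lemma}\label{lm:inv}
\begin{itemize}
\item[a)] A piece attached to the current key $\nu_i$ is attached to all current keys $\nu_{i'}$ with $i'>i$. Between queries, $D_i<\sigma_i$ and $v_i<\sigma_i$ for all $i$.
\item[b)] At most $k$ indices are created. They are distinct and lie in $\{1,\dots,2^k-1\}$. At all times, every index in a group is larger than $\nu^*$.
\item[c)] All slopes lie in $[\gamma,4^{-H}]$.
\end{itemize}
\end{lemma}
\begin{proof}
a) The first claim holds because $\nu_i$ is replaced whenever $\nu_{i'}$ is. A query of class $j$ increases only $v_j$ and the $D_i$ with $i>j$, each by at most $1$. A release therefore has index $i>j$. It resets $v_j$ and $D_2,\dots,D_i$, and it lowers each $D_{i'}$ with $i'>i$ by $D_i\ge1$. This restores the inequalities. If there is no release, then all $D_i<\sigma_i$, and a merge resets $v_j$ when it reaches $\sigma_j$.

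b) Each release kills mass at least $\sigma_2$, out of a total of at most $n$. Each merge uses up at least $\sigma_2$ queries. So there are at most $1+2n/\sigma_2\le2^H$ resets, and at most $H2^H\le k$ indices.

We show by induction that the indices in groups exceed $\nu^*$, and that among them older ones are larger. When the $r$-th index is created, all earlier ones are multiples of $2^{k-r+1}$ below $2^k$. The new index $\nu^*+2^{k-r}$ is thus different from all of them, below $2^k$, above $\nu^*$, and below every index in a group. When $\nu_i$ is released, it becomes the new $\nu^*$. The indices left in $G_{i+1},\dots,G_{H+1}$ are older than $\nu_i$, since these groups gain members only together with a reset of index at least $i$, and before the new $\nu_i$ is created. So they exceed the new $\nu^*$.

c) Class-$j$ queries change $\Gamma_\nu$ only while $\nu\in G_2\cup\dots\cup G_j$. The next reset of $v_j$ removes $\nu$ from this union for good. So this happens at most $\sigma_j$ times, and the total factor is at most $\exp(2)<8$ for each $j$. Hence $\Gamma_\nu\le8^H\gamma=4^{-H}$.
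\end{proof}

Next we show that the answers are consistent with the final function.

\begin{lemma}\label{lm:cons}
For each $s$, $g(y_s)=g_s(y_s)$ and $\nabla g(y_s)=\nabla g_s(y_s)$. Moreover, if $y_n=(z,w)$, then $g(y_n)\ge A_1([z]_+)$, where $A_1$ is taken in the final state.
\end{lemma}
\begin{proof}
The envelope $E$ never increases on $\{z\ge0\}$. This is clear for step 2. After a release of index $i$, the new $A_1,\dots,A_i$ are at most the old $A_i$, and the others are lowered by a constant. After a merge of index $j$, the new $A_1,\dots,A_j$ are at most the old $A_1$, and the others are unchanged.

Now fix a query $y_s=(z,w)$ of class $j$. Let $\zeta=[z]_+$, and let $E_0$ be the value of $E(\zeta)$ when the query arrives. We claim that after step 2, and hence at all later times,
\begin{equation}\label{eq:drop}
E(\zeta)\le E_0-j .
\end{equation}
For $i>j$, the choice of $j$ gives $A_i(\zeta)<E_0-i$. The function $A_j$ is lowered by $j$. For $i<j$, let $S:=\sum_{i<i'\le j}\sum_{\nu\in G_{i'}}\Gamma_\nu\zeta_\nu$ before step 2. Then $\delta_j-\delta_i-S=A_i(\zeta)-A_j(\zeta)\le j$. Since $\delta_j\ge2j\sigma_j$ and $\delta_i\le3i\sigma_i\le\frac32(j-1)\sigma_j$, we obtain
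\[
S\ge\tfrac12j\sigma_j+\tfrac32\sigma_j-j\ge\tfrac12j\sigma_j .
\]
Step 2 thus lowers $A_i(\zeta)$ by $2S/\sigma_j\ge j$. This proves \eqref{eq:drop}.

Let $x'=(z',w')$ be the minimizer in \eqref{eq:gs} at $y=y_s$. By the optimality conditions, there is a convex combination $(-\bar\Gamma,\bar\xi)$ of the gradients of $p_1,\dots,p_s$ such that $z'=[z+\bar\Gamma]_+$ and $w'=w-\bar\xi$. By Lemma~\ref{lm:inv}.c), $\zeta_\nu\le z'_\nu\le\zeta_\nu+4^{-H}$ for all $\nu$. The function $A$ in $p_s$ has at most $k$ nonzero slopes, so $A(z')\ge E_0-k\,16^{-H}\ge E_0-\frac12$. By orthogonality, $\langle\xi_s,w'\rangle\ge-\sqrt{j/2}$. Therefore
\begin{equation}\label{eq:piece}
p_s(x')\ge E_0-\tfrac12-\tfrac j2\ge E_0-j .
\end{equation}
For $r>s$ we have $\langle\xi_r,w'\rangle=0$. Since $p_r$ is nonincreasing in $z$ and $z'\ge\zeta$, \eqref{eq:drop} gives $p_r(x')\le E_0-j\le p_s(x')$. So the later pieces do not change the objective in \eqref{eq:gs} at $x'$, and they can only increase it elsewhere. The minimizer and the minimum value are therefore unchanged, which proves the first claim. For $s=n$, \eqref{eq:piece} and \eqref{eq:drop} give $g(y_n)\ge E_0-j\ge A_1(\zeta)$ in the final state.
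\end{proof}

The following potential argument is where the factor $H$ is gained.

\begin{lemma}\label{lm:budget}
Let $D$ be the total mass of the alive pieces. In the final state, $e\ge3n$ and $D\le5n/H$.
\end{lemma}
\begin{proof}
Let $\Phi:=\sum_{i=1}^H(D-D_i)$. It is nonnegative and starts at $0$. It changes in three ways.
\begin{itemize}
\item A new piece of class $j$ raises $D-D_i$ by $1/j$ for $i\le j$ and leaves the other terms unchanged. So it raises $\Phi$ by $1$.
\item A merge of index $j$ raises $\Phi$ by $\sum_{i\le j}D_i\le2\sigma_j$. It uses up $\sigma_j$ queries of class $j$, so all merges together add at most $2n$.
\item A release of index $i$ leaves $D-D_{i'}$ unchanged for $i'\ge i$, by Lemma~\ref{lm:inv}.a). For $i'<i$ it lowers this term by $D_i-D_{i'}\ge\sigma_i/2$, by the minimality of $i$. Since $\delta_i\le3i\sigma_i$, it lowers $\Phi$ by at least $(i-1)\sigma_i/2\ge\delta_i/12$.
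\end{itemize}
The total increase of $\Phi$ is at most $3n$. So releases lower $e$ by at most $36n$ in total, while class-$1$ queries lower it by at most $n$. Hence $e\ge3n$. Finally, $HD=\Phi+\sum_iD_i\le3n+2\sigma_H=5n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:hard}]
By Lemma~\ref{lm:cons}, the method run on $g$ produces exactly $y_1,\dots,y_n$. Let $j_s$ be the class of $y_s$, and define $\hat x=(\hat z,\hat w)$ from the final state by
\[
\hat z_\nu:=\begin{cases}41n/\gamma&\text{if $\nu$ is released},\\0&\text{otherwise},\end{cases}
\qquad \hat w:=-41n\sum_{s:\ p_s\text{ alive}}\sqrt{2/j_s}\;\xi_s .
\]
Since $k/\gamma^2=2^{12H}\le n/H$, Lemma~\ref{lm:budget} gives
\[
\norm{\hat x}^2\le(41n)^2(k/\gamma^2+2D)\le 11\cdot41^2n^3/H\le R_0^2 .
\]
Thus $\hat x\in X$. Every piece has constant term at most $40n$, and its other terms are nonpositive at $\hat x$. For an alive piece, the $w$-term equals $-41n$. Any other piece is attached to a released key $\nu$. By \eqref{eq:forms} and Lemma~\ref{lm:inv}.c), its coefficient of $z_\nu$ is at most $-\gamma$, which contributes at most $-41n$. Therefore
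\begin{equation}\label{eq:slater}
g(\hat x)\le\max_sp_s(\hat x)\le-n,\qquad 0\le f_*\le f(\hat x)\le41nk\,Q^{\nu^*}.
\end{equation}

a) By Slater's condition a multiplier exists, and $f_*\le f(\hat x)-\lambda^*n$. Hence $\lambda^*\le41kQ^{\nu^*}\le Q^{2^k}$, and $\log_2\lambda^*\le(5H+5)2^{4^H}\le2^{8^H}$.

b) Suppose that $y_n=(z,w)\in X$ and $g(y_n)\le n$. Lemmas~\ref{lm:inv}--\ref{lm:budget} give
\[
n\ge A_1(z)\ge3n-4^{-H}\sum_{\nu>\nu^*}z_\nu ,
\]
so $\sum_{\nu>\nu^*}z_\nu\ge2nk$. Since $\gamma Q=32$,
\begin{equation}\label{eq:fail}
f(y_n)\ge\gamma Q^{\nu^*+1}\cdot2nk=64nk\,Q^{\nu^*}>f(\hat x)+n\ge f_*+n .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Write $h=h(K,\mu)$. Minimizing an $L$-smooth convex function to accuracy $\ep$ over a ball of radius $R$, in sufficiently high dimension, requires $\Omega(\sqrt K)$ queries for deterministic methods \cite{NY,GN}. Adding the constraint $-1\le0$, whose multiplier is $0$, settles the case $h<80$.

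Let $h\ge80$ and $H:=\lfloor h/40\rfloor\ge2$. Then $K\ge2^{39H}$ and $\mu\ge2^{2^{2^{3H}}}$. Let $n$ be the largest multiple of $2^H$ with $2\cdot10^4n^2/H\le K$. Then $n\ge2^{13H}$ and $n=\Omega(\sqrt{Kh})$. Rescale the instance of Proposition~\ref{pr:hard} to
\[
\tilde X:=\frac R{R_0}X,\qquad \tilde f(x):=\frac\ep nf\Big(\frac{R_0}Rx\Big),\qquad \tilde g(x):=\frac\ep{cn}g\Big(\frac{R_0}Rx\Big),\qquad x^0:=0 .
\]
The function $c\tilde g$ is smooth with constant $\ep R_0^2/(nR^2)\le\ep K/R^2=L$. The multiplier becomes $c\lambda^*\le c\mu$. By part b), $n-1$ queries do not suffice to find an $\ep$-solution.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together prove Theorem~\ref{thm:main}.

\section{Simple Bilevel Optimization}\label{sec:bilevel}
Let $X$ be a closed convex set within distance $R$ of $x^0\in X$. Let $f$ and $g$ be scalar convex functions that are $L_f$-smooth and $L_g$-smooth. The simple bilevel problem is to minimize $f$ over the set of minimizers of $g$ on $X$. Denote its value by $f_*$. A \emph{weak solution} is a point $x\in X$ with $f(x)\le f_*+\ep_f$ and $g(x)\le\min_Xg+\ep_g$. The bisection methods in \cite{WSJ,ZCXZ} are within a logarithmic factor of the lower bound inherited from single-level optimization \cite{ZCXZ}. The next corollary closes this gap.

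\begin{corollary}
Let $K\ge1$. On the class of problems with $\max\{L_f/\ep_f,L_g/\ep_g\}R^2\le K$, the deterministic oracle complexity of finding a weak solution is $\Theta(\sqrt{K\Log K})$.
\end{corollary}
\begin{proof}
For the upper bound, use the accelerated gradient method \cite{Nes18} to compute a number $\hat g$ with $0\le\hat g-\min_Xg\le\ep_g/2$, in $O(\sqrt K)$ queries. As in \cite{ZCXZ}, minimize $f$ subject to $g-\hat g\le0$; the optimal value is at most $f_*$. Theorem~\ref{thm:upper} with $\ep=\ep_f$, $c=2\ep_f/\ep_g$ and $L=L_f+cL_g$ yields a weak solution, and $LR^2/\ep\le3K$.

For the lower bound, include the constant piece $p_0\equiv0$ in the maximum in \eqref{eq:gs}. Lemmas~\ref{lm:inv}--\ref{lm:budget} hold with the same proofs. Now $g\ge0$, and $g(\hat x)=0$ because all other pieces are negative at $\hat x$ by \eqref{eq:slater}. So $\hat x$ minimizes $g$ on $X$, and $f_*\le f(\hat x)$. By \eqref{eq:fail}, the output is not a weak solution for $\ep_f=\ep_g=n$. Choose $H$ and $n$ and rescale as in the proof of Theorem~\ref{thm:lower}, with $\mu=\infty$.
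\end{proof}

\section{Conclusion}\label{sec:concl}
Function constraints increase the deterministic oracle complexity of smooth convex optimization by the factor $\Theta\big(\sqrt{\min\{\Log K,\Log\Log\Log\mu\}}\big)$. This factor is far smaller than those in earlier methods, but it is unbounded. Since $O(\sqrt K)$ queries suffice when $F_*$ is given \cite{DLL}, it is precisely the cost of not knowing the optimal value.

The result has limits. The MLS method needs the bound $R$ and solves subproblems over all stored cuts, so we claim no counterpart of the matrix-vector bounds of ACGD-S \cite{ZL}. We do not exploit strong convexity, and we do not improve the linear rate of \cite{ZL} in that case. The lower bound uses an adaptive oracle in very high dimension. Whether randomized methods can do better remains open.

\begin{thebibliography}{99}
\bibitem{ABDFR} A.~Y. Aravkin, J.~V. Burke, D.~Drusvyatskiy, M.~P. Friedlander, and S.~Roy, \emph{Level-set methods for convex optimization}, Math. Program., 174 (2019).
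\bibitem{CH} Y.~Carmon and O.~Hinder, \emph{Making SGD parameter-free}, COLT, 2022.
\bibitem{DLL} Q.~Deng, G.~Lan, and Z.~Lin, \emph{Uniformly optimal and parameter-free first-order methods for convex and function-constrained optimization}, INFORMS J. Comput. (2026); arXiv:2412.06319.
\bibitem{FRPU} U.~Feige, P.~Raghavan, D.~Peleg, and E.~Upfal, \emph{Computing with noisy information}, SIAM J. Comput., 23 (1994).
\bibitem{GN} C.~Guzm\'an and A.~Nemirovski, \emph{On lower complexity bounds for large-scale smooth convex optimization}, J. Complexity, 31 (2015).
\bibitem{Lan15} G.~Lan, \emph{Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization}, Math. Program., 149 (2015).
\bibitem{LNN} C.~Lemar\'echal, A.~Nemirovskii, and Y.~Nesterov, \emph{New variants of bundle methods}, Math. Program., 69 (1995).
\bibitem{LNS} Q.~Lin, S.~Nadarajah, and N.~Soheili, \emph{A level-set method for convex optimization with a feasible solution path}, SIAM J. Optim., 28 (2018).
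\bibitem{LZ} Z.~Lin and Z.~Zhang, \emph{Accelerated prox-level methods for unknown piecewise-smooth optimization II: Function-constrained optimization}, arXiv:2609.03251, 2026.
\bibitem{NY} A.~S. Nemirovsky and D.~B. Yudin, \emph{Problem Complexity and Method Efficiency in Optimization}, Wiley, 1983.
\bibitem{Nes83} Y.~Nesterov, \emph{A method of solving a convex programming problem with convergence rate $O(1/k^2)$}, Dokl. Akad. Nauk SSSR, 269 (1983).
\bibitem{Nes18} Y.~Nesterov, \emph{Lectures on Convex Optimization}, Springer, 2018.
\bibitem{Sch} L.~J. Schulman, \emph{Communication on noisy channels: A coding theorem for computation}, FOCS, 1992.
\bibitem{WSJ} J.~Wang, X.~Shi, and R.~Jiang, \emph{Near-optimal convex simple bilevel optimization with a bisection method}, arXiv:2402.05415, 2024.
\bibitem{ZCXZ} H.~Zhang, L.~Chen, J.~Xu, and J.~Zhang, \emph{Functionally constrained algorithm solves convex simple bilevel problems}, NeurIPS, 2024; arXiv:2409.06530.
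\bibitem{ZL} Z.~Zhang and G.~Lan, \emph{Solving convex smooth function constrained optimization is almost as easy as unconstrained optimization}, arXiv:2210.05807, 2022; revised August 2026.
\bibitem{ZG} A.~Zoll and B.~Grimmer, \emph{A universally optimal primal-dual method for minimizing heterogeneous compositions}, preprint, 2025.
\end{thebibliography}
\end{document}
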